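\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title{Unique Continuation for Planar Heat Equations\\ with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove unique continuation for heat and Schr\"odinger equations in two space dimensions whose elliptic part $\Div(A\nabla)$ is real, uniformly elliptic and independent of time. The matrix $A$ is only measurable, and no boundary condition is imposed. There are three results.
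\begin{enumerate}
\item A solution in $I\times\Omega$ that vanishes in $I\times\omega$, with $\omega$ open and nonempty, vanishes identically. This includes systems with scalar elliptic part whose other coefficients are analytic in time.
\item Analyticity cannot be relaxed to smoothness, even for a real scalar equation with $A$ equal to the identity and a stationary H\"older continuous heat capacity.
\item Vector solutions of $|\Div(A\nabla U)|\le M|U|$ obey a vanishing-order bound that is linear in $M$ and independent of the number of components.
\end{enumerate}
The third result implies the first. To prove it, we project $U$ on a random direction and use a Carleman estimate in conformal coordinates adapted to that projection.
\end{abstract}

\textbf{Keywords}: unique continuation; parabolic equations; measurable coefficients; quasiconformal mappings; Carleman estimates.

\section{Introduction}

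Unique continuation for the heat equation says that the temperature in a small region, recorded over a time interval, determines the temperature in the whole body during that interval. It underlies approximate controllability and many uniqueness theorems for inverse problems. Landis and Oleinik \cite{LO} and Lin \cite{Lin} derived it for time-independent coefficients from elliptic theory. Time-dependent coefficients were treated in \cite{EF,AV,KT}, among other works.

All these theorems need about one spatial derivative of the diffusion matrix. In three or more space dimensions some such condition is necessary, since the stationary examples of Pli\'s \cite{Plis} and Miller \cite{Miller} have H\"older continuous coefficients and vanish on open sets. In one space dimension, measurable time-independent coefficients were handled by Alessandrini and Escauriaza \cite{AE}.

The plane lies between these two cases. By the theory of Bers and Nirenberg \cite{BN}, real scalar elliptic equations in two variables have unique continuation with measurable coefficients; see \cite{Al} for the general statement. If $A$ is symmetric and the temperature satisfies a homogeneous boundary condition, the eigenfunction argument of It\^o and Yamabe \cite{IY} transfers this to the heat equation. A local solution has no such expansion and need not be analytic in time. The reduction in \cite{LO,Lin} does not help either, because it produces an elliptic equation in three variables. To our knowledge, the local problem has remained open even for $\partial_tu=\Div(a(x)\nabla u)$ with a measurable scalar conductivity $a$. We solve it in Theorem \ref{th:main}.

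The difficulty is quantitative. Time frequencies up to $n$ can be isolated with an error $e^{-cn}$, and they turn the time derivative into a matrix potential of size $M\approx n$. We therefore need to propagate smallness for
\[
|\Div(A\nabla U)|\le M|U|
\]
at a cost $e^{CM}$. Even an extra logarithm in the exponent would defeat the argument. For the Laplacian the cost is $e^{CM^{2/3}}$ up to logarithms \cite{BK}, and the power $2/3$ is optimal for complex potentials \cite{Me}, but the proof needs regular leading coefficients. The quasiconformal methods of \cite{KSW,LMNN,LS} concern real scalar solutions. They use positive multipliers or nodal domains, which are not available for vectors. Theorem \ref{th:ell} gives the linear bound for every measurable $A$.

Our proof starts from the observation of \cite{BN} that each real scalar solution defines its own conformal structure. The components of $U$ define different structures, so we keep only one projection $g\cdot U$, where $g$ is a Gaussian vector. Its equation has a source controlled by $|U|$ rather than by $|g\cdot U|$. On a disc of radius $r$ adapted to $U$, this source dominates the projection with probability $O(Mr^2)$. Hence there are only $O(M)$ such discs on average. We pay for each of them with a bounded logarithmic charge in the weight of the classical $\bar\partial$ estimate \cite{Ho}. Logarithmic charges were used with that estimate by Donnelly and Fefferman \cite{DF}; see also \cite{LMNN}. The passage to the evolution equation uses a Gaussian localization in time, as in the theory of partially analytic coefficients \cite{Ta,RZ}.

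Section \ref{sec:set} contains the assumptions and statements. Section \ref{sec:red} constructs the scalar projection. Sections \ref{sec:ell} and \ref{sec:par} prove the elliptic and parabolic theorems. Three weighted inequalities are proved in Appendix \ref{app:w}, and the counterexample is built in Appendix \ref{app:c}.

\section{Setting and main results}\label{sec:set}

\subsection{Coefficients and solutions}

Let $\Omega\subset\R^2$ be open and connected, and let $I$ be an open interval. Put $L=\Div(A\nabla\,\cdot\,)$, acting on vectors componentwise.

\begin{assumption}\label{as}
\begin{enumerate}[(i)]
\item $A=A(x)$ is a real measurable $2\times2$ matrix, not necessarily symmetric. For some $\lambda>0$ it satisfies $\xi\cdot A\xi\ge\lambda|\xi|^2$ and $|A|\le\lambda^{-1}$ almost everywhere.
\item $P$ and $V$ are real-analytic maps from $I$ to $L^\infty(\Omega;\C^{N\times N})$.
\end{enumerate}
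\end{assumption}

We consider distributional solutions $u\in L^2_{\rm loc}(I;H^1_{\rm loc}(\Omega;\C^N))$ of
\begin{equation}\label{eq:main}
\partial_t(Pu)-Lu+Vu=0\qquad\text{in }I\times\Omega.
\end{equation}
The choice $P=p(x)>0$ gives the heat equation with a measurable heat capacity, and $P=-i$ gives the Schr\"odinger equation.

We write $B_R=B(0,R)$ for discs in the $x$-plane, and $\D$ for the unit disc in the conformal variable $\zeta$. In Sections \ref{sec:set}--\ref{sec:par}, constants $c,C$ depend only on $\lambda$ unless stated otherwise.

\subsection{Main theorems}

\begin{theorem}\label{th:main}
Let Assumption \ref{as} hold and let $u$ solve \eqref{eq:main}. If $u=0$ in $I\times\omega$ for a nonempty open set $\omega\subset\Omega$, then $u=0$ in $I\times\Omega$.
\end{theorem}

The next statement shows that the hypothesis on the time dependence is needed in some form.

\begin{theorem}\label{th:counter}
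There are real functions $p(x_1)$, $V(t,x)$ and $u(t,x)$, with $(t,x)\in\R\times\R^2$, such that
\[
p(x_1)\,\partial_tu-\Delta u+Vu=0
\]
and the following hold.
\begin{enumerate}[(a)]
\item $\frac12\le p\le2$, and $p\in C^\alpha(\R)$ for every $\alpha<1$.
\item $V$ is smooth, and all its derivatives are bounded.
\item $u$ is smooth, vanishes for $x_1\ge0$, and is not identically zero.
\end{enumerate}
\end{theorem}

Theorem \ref{th:main} rests on the following elliptic estimate.

\begin{theorem}\label{th:ell}
Let $A$ satisfy Assumption \ref{as}(i) in $B_1$. There are $R_0\in(0,\frac1{10}]$ and $C\ge1$, depending only on $\lambda$, with the following property. Let $N,M\ge1$, and let $U\in H^1(B_1;\R^N)$ be bounded, not identically zero in $B_{R_0}$, and satisfy
\[
|LU|\le M|U|\qquad\text{a.e. in }B_1.
\]
Put $\mathcal N=\log\bigl(\sup_{B_1}|U|/\sup_{B_{R_0}}|U|\bigr)$. Then
\begin{equation}\label{eq:order}
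\sup_{B_\eta}|U|\ge\eta^{\,C(M+\mathcal N)}\sup_{B_1}|U|,\qquad 0<\eta\le R_0.
\end{equation}
\end{theorem}

Taking $\eta=R_0/2$ and rearranging, we obtain $\vartheta=\vartheta(\lambda)\in(0,1)$ such that
\begin{equation}\label{eq:three}
\sup_{B_{R_0}}|U|\le e^{M}\Bigl(\sup_{B_{R_0/2}}|U|\Bigr)^{\vartheta}\Bigl(\sup_{B_1}|U|\Bigr)^{1-\vartheta}.
\end{equation}

\begin{remark}
By the examples in \cite{Plis,Miller}, Theorems \ref{th:main} and \ref{th:ell} are false in three space dimensions. We do not treat first-order spatial terms, time-dependent $A$, or vanishing at a single time. We also make no claim that the linear dependence on $M$ is optimal.
\end{remark}

\subsection{Classical estimates}

Let $f\in H^1(B(x,R))$ with $Lf\in L^2$. There is $\alpha=\alpha(\lambda)\in(0,1)$ such that
\begin{equation}\label{eq:DG}
\sup_{B(x,3R/4)}|f|+R^\alpha[f]_{C^\alpha(B(x,3R/4))}\le C\bigl(R^{-1}\|f\|_{L^2}+R\|Lf\|_{L^2}\bigr).
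\end{equation}
If $O\subset B(x,R)$ is open and $f\in H_0^1(O)$ satisfies $Lf\ge-f_0$, then
\begin{equation}\label{eq:max}
\sup_Of\le CR\|f_0\|_{L^2(O)}.
\end{equation}
See \cite[Theorems 8.24 and 8.16]{GT}. By projecting on unit vectors, \eqref{eq:DG} extends to vector functions with the same constant. So does the two-sided form of \eqref{eq:max}.

A $K$-quasiconformal map $\chi:\C\to\C$ satisfies
\begin{equation}\label{eq:qs}
\frac{|\chi(x)-\chi(y)|}{|\chi(x)-\chi(y')|}\le C_K\max\{t^K,t^{1/K}\},\qquad t=\frac{|x-y|}{|x-y'|},
\end{equation}
and, for every measurable subset $F$ of a disc $B$,
\begin{equation}\label{eq:area}
\frac{|\chi(F)|}{|\chi(B)|}\le C_K\Bigl(\frac{|F|}{|B|}\Bigr)^{1/K}.
\end{equation}
For these facts and the measurable Riemann mapping theorem, see \cite[Chapters 3, 5 and 13]{AIM}.

\section{Reduction to a scalar equation}\label{sec:red}

Let $U$ be as in Theorem \ref{th:ell}, normalized by $\sup_{B_1}|U|=1$. Let $\delta\in(0,1]$ be any number with $|U|\le\delta$ on $B_\eta$. We must prove that $\delta\ge\eta^{C(M+\mathcal N)}$. Append the constant $\delta$ to $U$ as an extra component, and keep the name $U$. Then
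\begin{equation}\label{eq:norm}
|LU|\le M|U|,\qquad\delta\le|U|\le2,\qquad\sup_{B_\eta}|U|\le2\delta,\qquad|U(x_*)|\ge e^{-\mathcal N}
\end{equation}
for some $x_*\in\overline{B_{R_0}}$.

\subsection{The local scale}

Let $h=c_0M^{-1/2}$, where $c_0\le\frac1{10}$ is a small constant. For $|x|\le\frac12$, let $r(x)$ be the largest $r\le h$ such that
\[
\operatorname{diam}U(B(x,r))\le\tfrac12\inf_{B(x,r)}|U|,
\]
and put $\eps(x)=Mr(x)^2\le c_0^2$. The defining property passes to subdiscs, so $r$ is $1$-Lipschitz. On $B(x,r(x))$ we have $\frac23|U(x)|\le|U|\le\frac32|U(x)|$. By \eqref{eq:DG},
\begin{equation}\label{eq:rlow}
r(x)\ge c\,\bigl(|U(x)|/M\bigr)^{1/\alpha}.
\end{equation}

\begin{lemma}\label{le:two}
Let $|x|\le\frac14$ and $r=r(x)<h$. There are probability measures $\nu^0$ on $B(x,r)$ and $\nu^1$ on $\overline{B(x,3r/2)}$ such that $\nu^i(B(y,t))\le Ct/r$ for all $y,t$, and
\[
|U(y)-U(y')|\ge c\bigl(|U(y)|+|U(y')|\bigr)\qquad\text{for }y\in\supp\nu^0,\ y'\in\supp\nu^1.
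\]
\end{lemma}

\begin{proof}
Put $w=|U(x)|$ and $z=|U-U(x)|$. Since $r$ is maximal, some $y_1\in\overline{B(x,r)}$ has $z(y_1)\ge w/6$. Convexity of the norm gives $Lz\ge-|LU|\ge-M(z+w)$.

Let $O$ be the component of $\{z>w/12\}\cap B(x,2r)$ containing $y_1$. If $\overline O$ did not meet $\partial B(x,2r)$, then \eqref{eq:max} would give
\[
\sup_Oz-w/12\le Cc_0^2\bigl(\sup_Oz+w\bigr),
\]
which is false for small $c_0$. Hence $O$ contains an arc from $y_1$ to $\partial B(x,3r/2)$. Send each $t\in[r,3r/2]$ to the first point of the arc at distance $t$ from $x$. Let $\nu^1$ be the image of normalized length under this map.

By \eqref{eq:DG}, $z\le w/24$ on a disc $B(x,cr)$. Let $\nu^0$ be normalized area on that disc. For $y,y'$ in the two supports,
\[
|U(y)-U(y')|\ge z(y')/2,\qquad|U(y)|+|U(y')|\le3w+z(y')\le37z(y').\qedhere
\]
\end{proof}

Fix $\beta\le\frac1{10}$, to be specified in the next subsection. Choose a maximal family of points $x_j\in\overline{B_{1/4}}$ for which the discs $B(x_j,\beta r(x_j)/5)$ are disjoint. It is finite by \eqref{eq:rlow}. Write
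\[
r_j=r(x_j),\quad\eps_j=\eps(x_j),\quad w_j=|U(x_j)|,\quad Q_j=B(x_j,\beta r_j),\quad Q_j^*=B(x_j,r_j/10).
\]
The discs $Q_j$ cover $\overline{B_{1/4}}$. Call $j$ and $k$ \emph{neighbours} if $Q_j^*$ meets $Q_k^*$. Each index has at most $C$ neighbours, and neighbours have comparable values of $r_j$, $\eps_j$ and $w_j$. The Lipschitz bound also gives
\begin{equation}\label{eq:incl}
Q_k\subset B(y,r(y)/2)\qquad\text{if }y\in Q_k^*,\text{ or if $y=x_j$ for a neighbour $j$ of $k$}.
\end{equation}
Put $\ell_j=\log\bigl(2/(|x_j-x_*|+r_j)\bigr)\ge1$. Comparison with the integral of $\log(2/|x-x_*|)$ over the disjoint discs yields
\begin{equation}\label{eq:sum}
\sum_j\eps_j\ell_j\le CM.
\end{equation}

\subsection{Conformal coordinates}

For a vector $g$, set $u_g=g\cdot U$ and $s=Lu_g=g\cdot LU$. Where $\nabla u_g\ne0$, use an orthonormal frame whose first vector is $\nabla u_g/|\nabla u_g|$. Write $A\nabla u_g=|\nabla u_g|(a,a')$ in this frame, and define
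\[
\mathsf B=\begin{pmatrix}a&a'\\ a'&(1+a'^2)/a\end{pmatrix}.
\]
Set $\mathsf B=\mathrm{Id}$ in the rest of the plane. Then $\mathsf B$ is symmetric, has determinant one, is uniformly elliptic with constants depending only on $\lambda$, and satisfies $\mathsf B\nabla u_g=A\nabla u_g$.

The measurable Riemann mapping theorem gives a $K$-quasiconformal map $\chi$, with $K=K(\lambda)$, that carries $\int\mathsf B\nabla f_1\cdot\nabla f_2$ to the Euclidean Dirichlet form. Thus
\begin{equation}\label{eq:flat}
\Delta(u_g\circ\chi^{-1})=\chi_*(s\dd x)\qquad\text{in }\chi(B_1),
\end{equation}
where $\chi_*$ denotes the push-forward of a measure. Normalize $\chi(0)=0$ and $\min_{|x|=1/4}|\chi|=2$. Then $2\D\subset\chi(B_{1/4})$, and \eqref{eq:qs} gives
\begin{equation}\label{eq:holder}
c|x-y|^K\le|\chi(x)-\chi(y)|\le C|x-y|^{1/K}\qquad\text{in }B_1.
\end{equation}

Let $\zeta_j=\chi(x_j)$, and let $D_j$ be the smallest disc centred at $\zeta_j$ that contains $\chi(Q_j)$. Denote its radius by $\rho_j$ and its concentric dilates by $tD_j$. By \eqref{eq:qs} we can fix $\beta=\beta(\lambda)$ so that $2D_j\subset\chi(Q_j^*)$. Again by \eqref{eq:qs}, neighbours have comparable $\rho_j$, and
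\begin{equation}\label{eq:local}
c\bigl(|y-y'|/r_j\bigr)^K\le|\chi(y)-\chi(y')|/\rho_j\le C\qquad\text{for }y,y'\in B(x_j,2r_j).
\end{equation}

The source in \eqref{eq:flat} need not be square integrable, so we smooth it. Partition $\overline{B_{1/4}}$ into Borel sets $\Pi_j\subset Q_j$. Let $\Phi$ be a smooth radial probability density supported in $\D$, and let $\Gamma=\frac1{2\pi}\log|\zeta|$. The kernel $\Gamma_0=\Gamma-\Gamma*\Phi$ is supported in $\overline\D$. Define
\[
v(\zeta)=u_g(\chi^{-1}(\zeta))-\sum_j\int_{\Pi_j}\Gamma_0\Bigl(\frac{\zeta-\chi(x)}{\rho_j}\Bigr)s(x)\dd x.
\]
In $2\D$ the function $v$ is smooth, and
\begin{equation}\label{eq:sigma}
\Delta v=\sum_j\int_{\Pi_j}\rho_j^{-2}\,\Phi\Bigl(\frac{\zeta-\chi(x)}{\rho_j}\Bigr)s(x)\dd x.
\end{equation}
The $j$th term in each sum is supported in $2D_j$. Put
\[
\ee(y)=r(y)\,\|s\|_{L^2(B(y,r(y)/2))},\qquad G_j=1+\frac{\ee(x_j)}{\eps_jw_j}.
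\]
By \eqref{eq:incl}, \eqref{eq:local} and the Cauchy--Schwarz inequality, there is $C_1=C_1(\lambda)$ such that
\begin{align}
|v(\chi(y))-u_g(y)|&\le C_1\ee(y)&&\text{for }|y|\le\tfrac12,\label{eq:close}\\
|\Delta v|&\le CG_j\eps_jw_j\rho_j^{-2}&&\text{on }D_j\cap2\D.\label{eq:lap}
\end{align}
For \eqref{eq:close} we used that $\log(|x-y|/r_j)$ has norm $O(r_j)$ in $L^2(Q_j)$ when $y\in Q_j^*$. None of these constants depends on $g$.

\subsection{Choice of the projection}

Now let $g$ be a standard Gaussian vector. The random variables in this subsection do not involve $\chi$. Each $\ee(y)$ is a Hilbertian seminorm of $g$, that is, the square root of a nonnegative quadratic form. By \eqref{eq:norm},
\begin{equation}\label{eq:mom}
\E\,\ee(y)^2\le C\eps(y)^2|U(y)|^2.
\end{equation}

\begin{lemma}\label{le:gauss}
Let $p_1,p_2$ be Hilbertian seminorms with $\E p_i(g)^2\le H^2$, where $H\ge1$. Let $\mathbf n$ be a unit vector. For $m\ge0$ and $t>0$,
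\[
\E\bigl[(1+p_1(g))^m\,\mathbf 1\{|g\cdot\mathbf n|\le t(1+p_2(g))\}\bigr]\le C_{m,H}\,t.
\]
\end{lemma}

\begin{proof}
All moments of $p_i(g)$ are bounded in terms of $H$, so we may assume $t\le1/(2H)$. Write $g=g_1\mathbf n+g'$ with $g'\perp\mathbf n$. We have $p_i(\mathbf n)\le H$ and $\E p_i(g')^2\le H^2$. On the event in question,
\[
|g_1|\le2t(1+p_2(g')),\qquad p_1(g)\le p_1(g')+1+p_2(g').
\]
Integrate first in $g_1$ and then in $g'$.
\end{proof}

If $r_j<h$, let $\nu_j^0,\nu_j^1$ be the measures of Lemma \ref{le:two} at $x_j$, and set
\begin{align*}
q_j(t)={}&|Q_j^*|^{-1}\,\bigl|\{y\in Q_j^*:|u_g(y)|\le tw_j+C_1\ee(y)\}\bigr|\\
&+(\nu_j^0\otimes\nu_j^1)\bigl\{(y,y'):|u_g(y)-u_g(y')|\le tw_j+C_1\ee(y)+C_1\ee(y')\bigr\}.
\end{align*}
Let $\gamma\in(0,\frac14)$ be a constant, to be fixed in Section \ref{sec:ell}. Call a number $t=2^k\eps_j\le1$, with $k\ge1$, \emph{admissible for $j$} if
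\[
r_j<h\qquad\text{and}\qquad q_j(t)<(\gamma G_j^{-2})^K.
\]
Let $t_j$ be the largest admissible number, and let $t_j=\eps_j$ if there is none. The \emph{charge} of the index $j$ is
\[
\mu_j=G_j^2\,\eps_j^2/t_j^2.
\]
Finally, put $R_1=\max\{\eta,r(0)\}$. By \eqref{eq:norm}, $\sup_{B_{R_1}}|U|\le3\delta$.

\begin{lemma}\label{le:choice}
There is a vector $g$ such that $\sum_j\mu_j\ell_j\le C_\gamma M$ and
\begin{equation}\label{eq:Y}
R^{-1}\|u_g\|_{L^2(B_R)}+R\|s\|_{L^2(B_R)}\le CM\sup_{B_R}|U|\qquad\text{for }R=1\text{ and }R=R_1.
\end{equation}
\end{lemma}

\begin{proof}
If $r_j=h$, then $\eps_j=c_0^2$ and $\E\mu_j=\E G_j^2\le C\eps_j$.

Let $r_j<h$ and $t\ge\eps_j$. The points that occur in $q_j$ satisfy $\eps(y),\eps(y')\le7\eps_j$. Apply Lemma \ref{le:gauss} with $p_1=G_j-1$ and with $\mathbf n$ parallel to $U(y)$ or to $U(y)-U(y')$. The hypotheses follow from \eqref{eq:mom} and Lemma \ref{le:two}. Fubini's theorem then gives
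\[
\E\bigl[G_j^{2+2K}q_j(t)\bigr]\le Ct.
\]
If $t_j=2^k\eps_j$, then $2^{k+1}\eps_j$ either exceeds $1$ or is not admissible. Therefore
\[
\E\mu_j\le4\eps_j^2\,\E G_j^2+\gamma^{-K}\sum_{k\ge0}4^{-k}\,\E\bigl[G_j^{2+2K}q_j(2^{k+1}\eps_j)\bigr]\le C_\gamma\eps_j.
\]
By \eqref{eq:sum}, $\E\sum_j\mu_j\ell_j\le C_\gamma M$. The two bounds \eqref{eq:Y} hold in expectation by \eqref{eq:norm}. Markov's inequality provides a $g$ that satisfies all three bounds.
\end{proof}

From now on $g$ is this vector, and $\chi$ and $v$ are the corresponding map and function.

\section{Proof of Theorem \ref{th:ell}}\label{sec:ell}

We need three weighted inequalities. Their constants do not depend on the weight. The proofs are in Appendix \ref{app:w}.

\begin{proposition}\label{pr:w}
Let $\varphi$ be smooth and subharmonic in an open set $O\subset\C$. Let $f$ be Lipschitz with compact support in $O$, extended by zero.
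\begin{enumerate}[(a)]
\item $\frac14\int|f|^2e^\varphi\Delta\varphi\le\int|\bar\partial f|^2e^\varphi$.
\item If $f$ is real, then $\int f^2e^\varphi\le C\,|\{f\ne0\}|\int|\nabla f|^2e^\varphi$.
\item Let $\nu$ be a probability measure on $H\D$, where $H\ge1$, such that $\int\log_+(1/|\zeta-\zeta'|)\dd\nu(\zeta')\le H$ for all $\zeta$. If $f$ is real and vanishes $\nu$-almost everywhere, then
\[
\int_\D f^2e^\varphi\le C_H\int\frac{|\nabla f|^2e^\varphi}{(1+|\zeta|^2)^2}.
\]
\end{enumerate}
\end{proposition}

Let $m\ge1$ and $\Lambda\ge1$ be parameters. Define
\[
\varphi=-m\log|\zeta|+\Lambda\sum_j\mu_j\log\bigl(|\zeta-\zeta_j|^2+\rho_j^2\bigr),\qquad
k_j=\frac{\rho_j^2}{(|\zeta-\zeta_j|^2+\rho_j^2)^2},\qquad\mathcal K=\sum_j\mu_jk_j.
\]
Then $\Delta\varphi=4\Lambda\mathcal K$ away from the origin, and $\int\mathcal K=\pi\sum_j\mu_j$.

Put $\tau=\frac12\min_{|x|=R_1/4}|\chi|$. By \eqref{eq:holder}, if $R_0$ and $c_0$ are small enough, then
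\begin{equation}\label{eq:small}
c\eta^K\le\tau\le\tfrac14,\qquad D_j\subset\tfrac14\D\quad\text{whenever }x_*\in Q_j.
\end{equation}
This fixes $R_0$ and $c_0$. Choose a smooth $\theta:\C\to[0,1]$, supported in $\{\tau/2<|\zeta|<1\}$ and equal to one on $\{\tau\le|\zeta|\le\frac12\}$. We require $|\nabla\theta|\le C/\tau$ in $\tau\D$ and $|\nabla\theta|\le C$ elsewhere.

Choose smooth cutoffs $0\le\psi_j\le1$, equal to one on $D_j$ and supported in $2D_j$, with $|\nabla\psi_j|\le C/\rho_j$. Put
\[
a_j=\eps_jw_j/\rho_j,\qquad b=\sum_ja_j\psi_j.
\]
The auxiliary function $b$ takes over from $\nabla v$ on the discs where the projection is too small. The discs $D_j$ cover $2\D$, and neighbours have comparable $a_j$. Hence
\begin{equation}\label{eq:b}
b\ge ca_j\quad\text{on }2D_j\cap\D,\qquad|\nabla b|\le Ca_j/\rho_j\quad\text{on }D_j.
\end{equation}
We compare the following three finite quantities:
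\begin{gather*}
T=\sum_jT_j,\qquad T_j=G_j^2a_j^2\rho_j^{-2}\int_{D_j}\theta^2e^\varphi,\\
X=\int\mathcal K\,\theta^2\bigl(|\nabla v|^2+b^2\bigr)e^\varphi,\qquad
\mathcal E=\int|\nabla\theta|^2\bigl(|\nabla v|^2+b^2+\mathcal Kv^2\bigr)e^\varphi.
\end{gather*}

\begin{lemma}\label{le:absorb}
There is a constant $C_2$, independent of $\gamma$, $\Lambda$ and $m$, such that
\[
\Lambda X\le C_2(T+\mathcal E),\qquad T\le C_2(X+\mathcal E)+C_2\gamma T.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:w}(a) to $\theta\,\partial v$ and to $\theta b$. By \eqref{eq:lap} and \eqref{eq:b}, we have $|\Delta v|^2+|\nabla b|^2\le CG_j^2a_j^2\rho_j^{-2}$ on $D_j\cap\D$. This gives the first inequality.

For the second, we estimate each $T_j$. If $t_j=\eps_j$, then $\mu_j=G_j^2$. Since $k_j\ge\rho_j^{-2}/4$ on $D_j$,
\begin{equation}\label{eq:bad}
T_j\le C\mu_j\int k_j\theta^2b^2e^\varphi.
\end{equation}
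Suppose now that $t_j$ is admissible, and put $d=t_jw_j$.

\emph{The set where $v$ is small.} By \eqref{eq:close}, \eqref{eq:area} and the bound on the first term of $q_j(t_j)$,
\[
|\{|v|\le d\}\cap2D_j|\le C\gamma G_j^{-2}\rho_j^2.
\]
Apply Proposition \ref{pr:w}(b) to $\theta\psi_j(d-|v|)_+$. Since $d=\min\{|v|,d\}+(d-|v|)_+$, we obtain
\begin{equation}\label{eq:FK}
\begin{aligned}
d^2\int_{D_j}\theta^2e^\varphi\le{}&2\int_{D_j}\theta^2\min\{|v|,d\}^2e^\varphi\\
&+C\gamma G_j^{-2}\int_{2D_j}\bigl(\rho_j^2\theta^2|\nabla v|^2+d^2\theta^2+\rho_j^2d^2|\nabla\theta|^2\bigr)e^\varphi.
\end{aligned}
\end{equation}

\emph{Two separated levels of $v$.} Let $\nu=\frac12\chi_*(\nu_j^0+\nu_j^1)$. Choose quantiles $l_0\le l_1$ such that
\[
\nu\{v\le l_0\}\ge\tfrac18,\qquad\nu\{v\ge l_1\}\ge\tfrac18,\qquad\nu\{l_0\le v\le l_1\}\ge\tfrac34.
\]
Each measure $\chi_*\nu_j^i$ gives mass at least $\frac12$ to the last set. If $l_1-l_0\le d$, then \eqref{eq:close} would make the second term of $q_j(t_j)$ at least $\frac14$. This contradicts admissibility, so $l_1-l_0>d$. The functions
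\[
f_0=\theta\min\{|v|,(v-l_0)_+\},\qquad f_1=\theta\min\{|v|,(l_1-v)_+\}
\]
therefore satisfy
\[
f_0+f_1\ge\theta\min\{|v|,d\},\qquad|\nabla f_i|\le\theta|\nabla v|+|v||\nabla\theta|.
\]
Each $f_i$ vanishes on a set of $\nu$-measure at least $\frac18$. By Lemma \ref{le:two} and \eqref{eq:local}, $\nu$ is supported in $CD_j$ and gives mass at most $Ct^{1/K}$ to any disc of radius $t\rho_j$. After rescaling $D_j$ to $\D$, Proposition \ref{pr:w}(c) applies to the normalized restriction of $\nu$ to $\{f_i=0\}$, with $H\le C$. It gives
\begin{equation}\label{eq:Hardy}
\int_{D_j}\theta^2\min\{|v|,d\}^2e^\varphi\le C\rho_j^4\int k_j\bigl(\theta^2|\nabla v|^2+v^2|\nabla\theta|^2\bigr)e^\varphi.
\end{equation}

\emph{Summation.} Insert \eqref{eq:Hardy} in \eqref{eq:FK} and multiply by $\mu_j\rho_j^{-4}$. Since $\mu_jd^2=G_j^2a_j^2\rho_j^2$, the result is
\[
T_j\le C\mu_j\int k_j\bigl(\theta^2|\nabla v|^2+v^2|\nabla\theta|^2\bigr)e^\varphi
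+C\gamma a_j^2\int_{2D_j}\bigl(\rho_j^{-2}\theta^2+|\nabla\theta|^2\bigr)e^\varphi.
\]
The set $2D_j\cap\D$ is covered by the discs $D_k$ of the neighbours of $j$, and $G_k\ge1$. Thus
\[
\sum_ja_j^2\rho_j^{-2}\int_{2D_j}\theta^2e^\varphi\le CT.
\]
By \eqref{eq:b}, the terms containing $|\nabla\theta|^2$ add up to at most $C\mathcal E$. Together with \eqref{eq:bad}, this proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ell}]
Fix $\gamma<\frac14$ with $C_2\gamma\le\frac12$, and then fix $\Lambda\ge4C_2^2$. Both depend only on $\lambda$. Lemma \ref{le:absorb} gives
\begin{equation}\label{eq:TE}
T\le C\mathcal E.
\end{equation}

\emph{Upper bound for $\mathcal E$.} Let $(R,\tau')$ be either $(1,1)$ or $(R_1,\tau)$, and put $S=M\sup_{B_R}|U|$. Then $2\tau'\D\subset\chi(B_{R/4})$. For $y\in B_{R/4}$ we have $r(y)\le5R/4$, so $B(y,r(y)/2)\subset B_R$. By \eqref{eq:incl}, every $Q_j$ for which $2D_j$ meets $2\tau'\D$ lies in $B_R$. Hence \eqref{eq:DG}, \eqref{eq:Y}, \eqref{eq:close} and \eqref{eq:sigma} give
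\[
\sup_{2\tau'\D}|v|+\int_{2\tau'\D}|\Delta v|\le CS.
\]
Testing $\Delta v$ against $v$ times the square of a cutoff yields $\int_{\tau'\D}|\nabla v|^2\le CS^2$. Moreover,
\[
\int_{\tau'\D}b^2\le C\sup_{B_R}|U|^2\sum_j\eps_j^2\le CS^2.
\]
By Lemma \ref{le:choice}, $\int\mathcal K\le CM$ and $\varphi\le-m\log|\zeta|+CM$ in $\D$. Adding the contributions of the two annuli that support $\nabla\theta$, we find
\begin{equation}\label{eq:up}
\mathcal E\le e^{CM}\bigl(2^m+\delta^2(2/\tau)^{m+2}\bigr).
\end{equation}

\emph{Lower bound for $T$.} Choose $j$ with $x_*\in Q_j$, so that $w_j\ge\frac23e^{-\mathcal N}$. If $D_j$ meets $\tau\D$, then $Q_j^*$ meets $B_{R_1}$. In that case $\delta\ge ce^{-\mathcal N}$, which is stronger than the desired bound.

Otherwise $\theta=1$ on $D_j$, by \eqref{eq:small}. Let $\zeta=\chi(y)\in D_j$. Then $y\in Q_j^*$, so $|y-x_*|\le r(y)/4\le(r_k+|y-x_k|)/4$ for every $k$. By \eqref{eq:holder},
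\[
|\zeta-\zeta_k|+\rho_k\ge c\bigl(|y-x_k|+r_k\bigr)^K\ge c\bigl(|x_*-x_k|+r_k\bigr)^K.
\]
Lemma \ref{le:choice} and \eqref{eq:small} now give
\[
\varphi\ge m\log4-C\sum_k\mu_k\ell_k\ge m\log4-CM\qquad\text{on }D_j.
\]
Also $a_j\ge cr_j^2w_j\ge e^{-C(M+\mathcal N)}$, by \eqref{eq:rlow}. Therefore $T\ge T_j\ge4^me^{-C(M+\mathcal N)}$.

Combining this with \eqref{eq:TE} and \eqref{eq:up}, we obtain
\[
4^me^{-C(M+\mathcal N)}\le2^m+\delta^2(2/\tau)^{m+2}.
\]
Take $m=C'(M+\mathcal N)$ with $C'$ so large that the left side is at least $2^{m+1}$. Then $\delta^2\ge(\tau/2)^{m+2}$. Since $\tau\ge c\eta^K$ and $\eta\le\frac1{10}$, it follows that $\delta\ge\eta^{C(M+\mathcal N)}$. This proves \eqref{eq:order}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:par}

We first propagate the vanishing across one annulus.

\begin{lemma}\label{le:step}
There is $\kappa=\kappa(\lambda)\in(0,1)$ with the following property. Let $P,V$ be holomorphic in $\{|t|<3\}$, with values in $L^\infty(B_2;\C^{N\times N})$ and norms at most $\kappa$. Let $u\in L^2((-1,1);H^1(B_2))$ solve \eqref{eq:main}. If $u=0$ in $(-1,1)\times B_{R_0/2}$, then $u=0$ in $(-\frac12,\frac12)\times B_{R_0}$.
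\end{lemma}

\begin{proof}
We may assume $\|u\|_{L^2((-1,1)\times B_2)}\le1$. Let $t_0\in(-\frac12,\frac12)$ be a Lebesgue point of $t\mapsto u(t)\in L^2(B_2)$. Expand
\[
P(t_0+t)=\sum_{l\ge0}P_lt^l,\qquad V(t_0+t)=\sum_{l\ge0}V_lt^l,\qquad\|P_l\|,\|V_l\|\le\kappa2^{-l}.
\]
Fix a smooth cutoff $0\le\phi\le1$, supported in $(-\frac12,\frac12)$ and equal to one on $[-\frac14,\frac14]$. For a large integer $n$, define the moments
\[
U_k(x)=\int t^ke^{-nt^2}\phi(t)\,u(t_0+t,x)\dd t,\qquad k\ge0.
\]
They satisfy $\|U_k\|_{L^2(B_2)}\le2^{-k}$. Integrating by parts in time, with $U_{-1}=0$, we get
\[
LU_k=\sum_{l\ge0}\bigl[P_l(2nU_{k+l+1}-kU_{k+l-1})+V_lU_{k+l}\bigr]-\int t^ke^{-nt^2}\phi'(t)\,(Pu)(t_0+t)\dd t.
\]
Let $U=(U_0,\dots,U_n)$, regarded as a real vector. Treat the last integral, and all terms with an index above $n$, as errors. Then
\[
LU=\mathcal A(x)U+f,\qquad|\mathcal A|\le2\kappa(3n+1)\le8\kappa n,\qquad\|f\|_{L^2(B_2)}\le Cn^{3/2}e^{-n/16}.
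\]

Let $Z\in H_0^1(B_2)$ solve $LZ=f$, and put $\delta=e^{-n/20}$. By \eqref{eq:max}, $|Z|\le\delta$ for large $n$. The vector $W=(U-Z,\delta)$ therefore satisfies
\[
|LW|\le12\kappa n|W|,\qquad\sup_{B_{R_0/2}}|W|\le2\delta,\qquad\sup_{B_1}|W|\le Cn,
\]
where the last bound follows from \eqref{eq:DG}. The number of components of $W$ grows with $n$, but \eqref{eq:three} does not depend on it. Thus
\[
\sup_{B_{R_0}}|W|\le Cn\exp\bigl(12\kappa n-\vartheta n/20\bigr).
\]
Take $\kappa=\vartheta/480$. Then $\sqrt n\,U_0\to0$ uniformly on $B_{R_0}$. On the other hand, $\sqrt{n/\pi}\,U_0\to u(t_0)$ in $L^2(B_2)$. Hence $u(t_0)=0$ in $B_{R_0}$, for almost every $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $x\in\Omega$ and a compact interval $I'\subset I$. Join a point of $\omega$ to $x$ by a polygonal path in $\Omega$. The coefficients $P,V$ extend holomorphically to a complex neighbourhood of $I'$, with norms at most some $C_0$. For small $R>0$, put $a=C_0R^2/\kappa$.

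Rescale space by $R$ around a point $x_0$ of the path, and time by $a$ around a point of $I'$. The new coefficients are $R^2P/a$ and $R^2V$, and they satisfy the hypotheses of Lemma \ref{le:step} when $R$ is small. Consequently, for $(t_-,t_+)\subset I'$,
\[
u=0\text{ in }(t_-,t_+)\times B(x_0,R_0R/2)\quad\Longrightarrow\quad u=0\text{ in }(t_-+a,t_+-a)\times B(x_0,R_0R).
\]
We may then move $x_0$ a distance $R_0R/2$ along the path and repeat. We reach $x$ after $O(R^{-1})$ steps, and the time interval has been shortened by $O(aR^{-1})=O(R)$ in total. Since $R$ can be arbitrarily small, $u$ vanishes near $(t,x)$ for every interior point $t$ of $I'$. As $x$ and $I'$ were arbitrary, $u=0$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{pr:w}}\label{app:w}

Put $F=fe^{\varphi/2}$. For the operator $\mathcal D=\bar\partial-\frac12\bar\partial\varphi$ we have $\mathcal DF=e^{\varphi/2}\bar\partial f$ and $\mathcal D^*\mathcal D-\mathcal D\mathcal D^*=\frac14\Delta\varphi$. This proves (a), which is the basic estimate of \cite{Ho}.

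For real $f$, integration by parts gives
\begin{equation}\label{eq:gs}
\int|\nabla f|^2e^\varphi=\int|\nabla F|^2+\int\bigl(\tfrac12\Delta\varphi+\tfrac14|\nabla\varphi|^2\bigr)F^2\ge\int|\nabla F|^2.
\end{equation}
The planar Sobolev inequality yields $\|F\|_2\le C\|\nabla F\|_1\le C|\{F\ne0\}|^{1/2}\|\nabla F\|_2$. This proves (b).

For (c), note that $f$ is continuous and so vanishes on $\supp\nu$. Replacing $f$ by $(|f|-t)_+$ and letting $t\downarrow0$, we may assume that it vanishes near $\supp\nu$. The function
\[
\varphi_1(\zeta)=-4\int\log|\zeta-\zeta'|\dd\nu(\zeta')
\]
is harmonic off $\supp\nu$. Moreover, $e^{\varphi_1}$ is comparable to $(1+|\zeta|^2)^{-2}$, with constants depending only on $H$. Apply \eqref{eq:gs} with the weight $\varphi+\varphi_1$ and with $F=fe^{(\varphi+\varphi_1)/2}$. It remains to show that $\int_\D F^2\le C_H\int|\nabla F|^2$.

Let $\nu'$ be normalized area on $H\D$. The measure $\nu'-\nu$ has total mass zero and a logarithmic potential bounded by $C_H$. Hence the gradient of that potential has $L^2$ norm at most $C_H$. It follows that
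\[
\Bigl|\int F\dd\nu'\Bigr|=\Bigl|\int F\dd(\nu'-\nu)\Bigr|\le C_H\|\nabla F\|_2.
\]
The Poincar\'e inequality on $H\D$ completes the proof.\qed

\section{Proof of Theorem \ref{th:counter}}\label{app:c}

We follow the scheme of Pli\'s \cite{Plis}, in which a solution is passed through a sequence of ever faster modes. Here time serves as the second tangential variable. Write $\mathcal L=p\,\partial_t-\Delta$. For $j\ge j_0$, where $j_0$ is large and even, set
\[
m_j=e^{(\log j)^2},\qquad\delta_j=\frac{m_{j+1}}{m_j}-1\sim\frac{2\log j}j,\qquad l_j=\frac1{j(\log j)^2},\qquad X_j=-\sum_{i\ge j}l_i.
\]

\emph{The heat capacity.} Let $J_j$ be the middle half of $[X_j,X_{j+1}]$. Take $p=1$ outside $(X_{j_0},0)$ and near each $X_j$. On $[X_j,X_{j+1}]$ choose $p$ smooth, with
\[
\sqrt p=1+3(-1)^{j+1}\delta_j\quad\text{on }J_j,\qquad|(\sqrt p-1)^{(k)}|\le C_k\delta_jl_j^{-k}\quad(k\ge0).
\]
Since $\delta_jl_j^{-\alpha}\to0$ for every $\alpha<1$, property (a) holds.

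\emph{The modes.} For even $j$, let
\[
u_j=A_j(x_1)\cos(m_jx_2),\qquad A_j=c_je^{-m_jx_1}.
\]
For odd $j$, let
\[
u_j=\operatorname{Re}\bigl(e^{2im_j^2t}\Psi_j(x_1)\bigr),\qquad A_j=|\Psi_j|,\qquad\Psi_j''=2im_j^2p\,\Psi_j\quad\text{on }[X_{j-1},X_{j+1}].
\]
In both cases $\mathcal Lu_j=0$. To select $\Psi_j$, put $q_0=(1+i)m_j\sqrt p$ and $z=-\Psi_j'/\Psi_j-q_0$. Then
\[
z'=(2q_0+z)z-q_0'.
\]
Solve this equation backwards from $z(X_{j+1})=0$. As long as $|z|\le m_j/2$, we have $\operatorname{Re}(2q_0+z)\ge m_j$. Hence $|z|\le\sup|q_0'|/m_j\le C(\log j)^3$ on the whole interval. Thus $A_j$ decays at the rate $m_j\sqrt p+O((\log j)^3)$ when $j$ is odd.

For both parities, our choice of $p$ now gives
\[
\bigl(\log(A_{j+1}/A_j)\bigr)'\ge\delta_jm_j\qquad\text{on }J_j.
\]
Normalize the modes successively so that $A_j=A_{j+1}$ at the midpoint of $J_j$. Put
\[
\epsilon_j=\exp(-\delta_jm_jl_j/8)=\exp\bigl(-m_j^{1-o(1)}\bigr).
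\]
Then $A_{j+1}\le\epsilon_jA_j$ on the first quarter of $J_j$, and $A_j\le\epsilon_jA_{j+1}$ on its last quarter.

\emph{Gluing.} Let $\tilde u=u_{j_0}$ for $x_1\le X_{j_0}$, and let $\tilde u=0$ for $x_1\ge0$. On $[X_j,X_{j+1}]$, put
\[
\tilde u=\theta_j^-(x_1)u_j+\theta_j^+(x_1)u_{j+1}.
\]
Here $\theta_j^+$ rises from $0$ to $1$ inside the first quarter of $J_j$, and $\theta_j^-$ falls from $1$ to $0$ inside the last quarter. Their $k$th derivatives are $O(l_j^{-k})$.

Let $\mathsf A$ equal $A_j$ before the midpoint of $J_j$ and $A_{j+1}$ after it. This function is continuous and decays at a rate at least $m_j/2$ on $[X_j,X_{j+1}]$. Hence $\mathsf A\le C\exp(-m_j^{1-o(1)})$ there. The derivatives of $\tilde u$ of order $k$ are $O(m_j^{2k}\mathsf A)$. So $\tilde u$ is smooth, and it is flat at $x_1=0$.

\emph{A real potential.} The residual $R=\mathcal L\tilde u$ is supported inside the first and last quarters of the intervals $J_j$. On such a quarter, the derivatives of $R$ of order $k$ are $O(m_j^{2k+2}\epsilon_j\mathsf A)$. One mode dominates there, and its explicit form shows that
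\[
Q:=|\nabla\tilde u|^2+m_j^2\tilde u^2\ge c\,m_j^2\mathsf A^2.
\]
Put $\sigma=R/(2Q)$ on these quarters and $\sigma=0$ elsewhere, and define $u=\tilde u(1+\sigma\tilde u)$. Since $R=2\sigma Q$,
\[
\mathcal Lu=\tilde u\,Y,\qquad Y=2m_j^2\sigma\tilde u+2\sigma R+\tilde u\,\mathcal L\sigma-4\nabla\sigma\cdot\nabla\tilde u.
\]
The derivatives of $\sigma$ of order $k$ are $O(m_j^{C_k}\epsilon_j/\mathsf A)$. Hence $\sigma\tilde u$ and $Y$, together with each of their derivatives, tend to zero faster than any power of $1/m_j$. For large $j_0$ we have $|\sigma\tilde u|\le\frac12$ everywhere. Then $V=-Y/(1+\sigma\tilde u)$ is real and satisfies (b). The function $u$ satisfies (c), and $\mathcal Lu+Vu=0$.\qed

\end{document}
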